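\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Remarks}{\noindent\textbf{Remarks.} }

\title{Intervals in sums of self-similar Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\mathbb R$ be a self-similar set with two multiplicatively
independent contraction ratios. We prove that $K+K$ and $K-K$ contain
intervals as soon as $\dim K>1/2$. More generally, every sum of $k$ affine
copies of $K$ contains an interval when $\dim K>1/k$. The threshold is sharp,
and no separation, thickness, Diophantine or genericity assumption is made.

The proof produces a projection of a homogeneous subset of $K^k$ which covers
an interval with room to spare, so that all nearby projections do as well.
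It is found by applying Bourgain's discretized projection theorem to the lines
that appear when one zooms in along a slice.
\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $K\subset\mathbb R$ be a self-similar set, that is, a nonempty compact set
such that
$$
K=\bigcup_{i=1}^p f_i(K),\qquad f_i(x)=\rho_ix+b_i,\quad 0<|\rho_i|<1.
$$
We call $K$ \emph{non-lattice} if $\log|\rho_i|/\log|\rho_j|\notin\mathbb Q$
for some $i,j$, and we write $\dim$ for Hausdorff dimension.
The expectation that a sum of dynamically defined Cantor sets contains an
interval when their dimensions add up to more than one goes back to
Palis~\cite{Palis}. Moreira--Yoccoz~\cite{MY} confirmed it for an open dense
set of pairs of nonlinear Cantor sets. Their proof perturbs the sets, so it
does not decide the question for a given one. Peres--Shmerkin~\cite{PS} proved
the counterpart for dimension with no perturbation: in particular
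$\dim(K+K)=\min(1,2\dim K)$ for every non-lattice $K$.

We show that above the critical dimension such sums always contain intervals:

\begin{theo}\label{t:sum}
Let $K\subset\mathbb R$ be a non-lattice self-similar set, let $k\geq2$, and
assume that $\dim K>1/k$. Then for all nonzero $c_1,\dots,c_k\in\mathbb R$ the
set $c_1K+\dots+c_kK$ is the closure of its interior.

More generally, let $\varphi\in C^1(\mathbb R^k;\mathbb R)$, and let
$x\in K^k$ satisfy $\partial_i\varphi(x)\neq0$ for all $i$. Then $\varphi(x)$
lies in the closure of the interior of $\varphi(K^k)$.
\end{theo}

\Remarks
1. If $\dim K<1/k$ then the sum has dimension less than one, because the box
and Hausdorff dimensions of $K$ agree. The non-lattice assumption is also
needed. The set $K$ with digits $0,1,2$ in base $7$ has dimension above $1/2$,
while $\dim(K+K)=\log5/\log7$.

\noindent 2. Take $f_1(x)=ax$ and $f_2(x)=1-b+bx$, where $a,b>0$, $a+b<1$ and
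$\log a/\log b\notin\mathbb Q$. Then $K\pm K$ contains an interval if
$\sqrt a+\sqrt b>1$, and has measure zero if $\sqrt a+\sqrt b<1$.
The gap lemma of Newhouse~\cite{Newhouse} needs the thickness
$\min(a,b)/(1-a-b)$ to be at least one. Under our condition the thickness can
be arbitrarily small.

\noindent 3. Intervals were known to appear in sums of sufficiently many
copies of $K$ (Astels~\cite{Astels}, Feng--Wu~\cite{FengWu}), and after a
small perturbation within the class of self-similar sets
(Takahashi~\cite{Takahashi}). Positive measure was known outside small
exceptional sets of parameters (Shmerkin--Solomyak~\cite{ShSo},
Shmerkin~\cite{Shmerkin}). We do not know of an earlier proof that $K+K$ has
positive measure for every non-lattice $K$ with $\dim K>1/2$.

\noindent 4. The proof uses that the summands have large homogeneous subsets
with a common contraction ratio. It does not treat an arbitrary pair of
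self-similar sets with unrelated ratios, although Theorem~\ref{t:stable} below
covers all pairs close to $(K,K)$.

\smallskip

Theorem~\ref{t:sum} rests on a statement about projections of finite
approximations to a planar set. A \emph{homogeneous system} in $\mathbb R^d$
is a pair $(\lambda,D)$, where $0<\lambda<1$ and $D\subset\mathbb R^d$ is
finite. For a word $w=w_0\dots w_{m-1}\in D^m$ put
$$
p_w:=\sum_{i<m}\lambda^iw_i,\qquad f_w(x):=p_w+\lambda^mx.
$$
The attractor $F$ consists of the sums $\sum_{i\geq0}\lambda^iw_i$. Let $\mu$
be the law of this sum when the digits are independent and uniform in $D$.
The system is \emph{separated} if the sets $f_w(F)$, $w\in D$, are disjoint.
For $s\in\mathbb R$ put $\pi_s(x,y):=x+sy$.

\begin{theo}\label{t:net}
Let $(\lambda,D)$ be a separated homogeneous system in $\mathbb R^2$ with
$\dim F>1$. Then for almost every $s$ the measure $\pi_s\mu$ has a continuous
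density $u_s$, and for each compact set $J\subset\{u_s>0\}$
\begin{equation}\label{e:net}
\max_{t\in J}\ \min_{w\in D^m}|t-\pi_sp_w|=o(\lambda^m)
\quad\text{as }m\to\infty.
\end{equation}
\end{theo}

\Remarks
1. Densities in $L^q$, $q<\infty$, were obtained in~\cite{ShSo,Shmerkin}.
The Sobolev estimates of Peres--Schlag~\cite{PeresSchlag} give continuous
densities on lines only for measures of dimension greater than two. For random
fractals, continuous densities were obtained by
Shmerkin--Suomala~\cite{ShSu}.

\noindent 2. The proof, given in~\S\ref{s:decay}, studies the lines obtained
by zooming in along a slice of $F$. They have a little more dimension than the
trivial amount because distinct words project to separated points. The
sum-product phenomenon, in the form of Bourgain's projection
theorem~\cite{Bourgain}, raises this dimension to almost two, and an $L^2$
estimate then applies. This three-step scheme is the one used for random walks
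by Bourgain--Furman--Lindenstrauss--Mozes~\cite{BFLM} and
B\'enard--He~\cite{BenardHe}. In our setting the available steps depend on the
line, and we control this dependence by Shmerkin's bound on
slices~\cite{Shmerkin}.

\smallskip

Passing to small copies of $K$ in Theorem~\ref{t:sum} produces a dense but
countable set of slopes, so an interval for almost every slope would not be
enough. However, \eqref{e:net} for a single large $m$ already forces an
interval, and it does so for all nearby slopes too. This is the recurrence
mechanism of~\cite{MY}, and we carry it out in~\S\ref{s:cover}.

\subsection{Stable intersections and planar sets}

The same argument has two further consequences. The first says that $K$ has
stable intersections with its own affine copies, in the sense of~\cite{MY}.

\begin{theo}\label{t:stable}
Let $K$ be non-lattice with $\dim K>1/2$, and let $c\neq0$, $0<\alpha<1$.
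Fix a compact interval $I_0$ which each $f_i$ maps into its interior. Then
there exist an open interval $I\neq\emptyset$ and $\varepsilon_0>0$ such that
$I\subset K_1+cK_2$ whenever $K_1,K_2$ are the attractors of systems
$(g_i)_{i=1}^p$, $(h_i)_{i=1}^p$ which are $\varepsilon_0$-close to
$(f_i)_{i=1}^p$ in $C^{1+\alpha}(I_0)$.
\end{theo}

The second concerns planar sets with dense rotations. All their projections
have the expected dimension by~\cite{PS}.

\begin{theo}\label{t:plane}
Let $E\subset\mathbb R^2$ be a self-similar set with $\dim E>1$. Assume that
the orthogonal parts of its defining maps generate a dense subgroup of
$\mathrm O(2)$. Then every orthogonal projection of $E$ to a line contains an
interval. So does $\varphi(E)$ for every $\varphi\in C^1(\mathbb R^2;\mathbb R)$
whose gradient does not vanish identically on $E$.
\end{theo}

We use a reflection to cancel rotations, so dense subgroups of
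$\mathrm{SO}(2)$ are not covered.

\section{Homogeneous systems and their slices}\label{s:structure}

This section reduces to homogeneous systems and collects the estimates needed
in~\S\ref{s:decay}.

\subsection{Homogeneous subsystems}

For a separated homogeneous system we have $\dim F=\log\#D/\log(1/\lambda)$.
There is also a constant $c>0$ such that
\begin{equation}\label{e:sep}
|p_w-p_{w'}|\geq c\lambda^j
\quad\text{if $w,w'\in D^m$ first differ at the index $j$.}
\end{equation}
To see this, append the same infinite tail to both words.
The next lemma is a variant of an approximation argument from~\cite{PS}.

\begin{lemm}\label{l:sub}
Let $E\subset\mathbb R^d$ be self-similar with $\dim E>\beta>0$. Assume that
$d=1$, or that $d=2$ and some defining map reverses orientation, or that the
defining system is homogeneous. Then some finite family of compositions of the
defining maps is a separated homogeneous system whose attractor has dimension
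greater than $\beta$.
\end{lemm}

\begin{proof}
Fix $\beta'\in(\beta,\dim E)$. For small $\tau>0$ take at least
$\tau^{-\beta'}$ points of $E$ which are $3\tau$-separated. Each of them lies
in a set $g(E)$ of diameter at most $\tau$, where $g$ is a composition of
length $O(\log(1/\tau))$ and of ratio comparable to $\tau$. These sets are
disjoint.

The linear parts of the defining maps generate a virtually abelian group,
which has polynomial growth. Hence at least
$\tau^{-\beta'}(\log(1/\tau))^{-C}$ of the maps $g$ have the same linear part
$U$. In the second case, compose these maps on the right with an orientation
reversing generator if necessary, so that $\det U<0$. In all cases $U^2$ is
now a positive multiple of the identity.

The compositions of two of the selected maps form a homogeneous system. It is
separated because its attractor lies in $E$, and its dimension exceeds $\beta$
for small $\tau$.
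\end{proof}

\subsection{Typical slopes}

Until the end of~\S\ref{s:decay} we fix a system as in Theorem~\ref{t:net} and
write
$$
\#D=\lambda^{-1-\sigma},\qquad 0<\sigma\leq1.
$$
We also fix $A\geq1$ and consider slopes $|s|\leq A$. Constants may depend on
these data. For $v=(v_1,v_2)\in\mathbb R^2$ we have
\begin{equation}\label{e:trans}
\text{either }|v_2|\geq\frac{|v|}{2A+2},\quad\text{or }
|\pi_sv|\geq\frac{|v|}2\text{ for all }|s|\leq A.
\end{equation}

We use the following special case of~\cite[Theorem~6.2 and Lemma~1.7]{Shmerkin}.

\begin{prop}\label{p:shmerkin}
Let $(\lambda,D')$ be a homogeneous system in $\mathbb R$ with
$\#D'\geq1/\lambda$, and let $\mu'$ be its measure with uniform digits.
Assume that for some $c>0$ we have $|p_w-p_{w'}|\geq c^m$ for all $m$ and all
distinct $w,w'\in(D')^m$. Then for each $\varepsilon>0$ there is
$C_\varepsilon$ such that $\mu'(J)\leq C_\varepsilon|J|^{1-\varepsilon}$ for
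all intervals $J$ with $|J|\leq1$.
\end{prop}

\begin{lemm}\label{l:slopes}
There are Borel sets $S\subset[-A,A]$, of measure arbitrarily close to $2A$,
with the following properties. Uniformly in $s\in S$ and $t\in\mathbb R$,
\begin{gather}
\label{e:expsep}
|\pi_sp_w-\pi_sp_{w'}|\geq C^{-1}\lambda^{6m}
\quad\text{for all distinct }w,w'\in D^m,\\
\label{e:slice}
\#\{w\in D^m\colon|\pi_sp_w-t|\leq\lambda^m\}\leq\lambda^{-\sigma m-o(m)}.
\end{gather}
\end{lemm}

\begin{proof}
By~\eqref{e:trans}, the set of $s\in[-A,A]$ with $|\pi_sv|\leq\tau$ has
measure at most $C\tau/|v|$. Apply this with $\tau=\lambda^{6m}$ to the at
most $\lambda^{-4m}$ vectors $v=p_w-p_{w'}$. By~\eqref{e:sep} the total
measure is $O(\lambda^m)$. The Borel--Cantelli lemma gives~\eqref{e:expsep}
for almost every $s$, with $C$ depending on $s$, once we discard the countably
many slopes at which two of the points coincide.

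For such $s$, Proposition~\ref{p:shmerkin} applies to $\pi_s\mu$. Each word
counted in~\eqref{e:slice} contributes mass $\lambda^{(1+\sigma)m}$ to
$[t-C\lambda^m,t+C\lambda^m]$. This gives~\eqref{e:slice} for fixed $s$,
uniformly in $t$. By Egorov's theorem both bounds are uniform on a set of
nearly full measure.
\end{proof}

\subsection{An $L^2$ estimate}

Let $\psi:\mathbb R^2\to\mathbb R$ be a compactly supported Lipschitz function
such that
\begin{equation}\label{e:psi}
\psi(s,x)=0\ \text{ for }|s|>A,\qquad
\int_{\mathbb R}\psi(s,x)\,dx=0\ \text{ for all }s.
\end{equation}
The oscillation of the projected points at the scale $\lambda^m$ is measured by
$$
G_m(s,t):=\lambda^{\sigma m}\sum_{w\in D^m}
\psi\big(s,\lambda^{-m}(t-\pi_sp_w)\big).
$$
The usual transversality computation shows that it is small on average:

\begin{lemm}\label{l:L2}
For $m\geq1$ we have $\iint|G_m|^2\,ds\,dt\leq Cm\lambda^{\sigma m}$.
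\end{lemm}

\begin{proof}
The function $\Psi(s,x):=\int\psi(s,y)\psi(s,y+x)\,dy$ is Lipschitz, is
compactly supported, and satisfies~\eqref{e:psi}. The integral in question
equals
\begin{equation}\label{e:L2}
\lambda^{(2\sigma+1)m}\sum_{w,w'\in D^m}
\int\Psi\big(s,\lambda^{-m}\pi_s(p_w-p_{w'})\big)\,ds.
\end{equation}
Let $w,w'$ first differ at the index $j$, with $j:=m$ if $w=w'$, and put
$v=p_w-p_{w'}$. We claim that the corresponding integral is
$O(\lambda^{2(m-j)})$.

If $|v|\leq C\lambda^m$ then $m-j=O(1)$ by~\eqref{e:sep}, and the claim is
trivial. Otherwise, by~\eqref{e:trans}, the integrand vanishes unless
$|v_2|\geq|v|/(2A+2)$. In that case only an interval of values of $s$ of
length $O(\lambda^{m-j})$ contributes. Freezing the first argument of $\Psi$
on this interval costs $O(\lambda^{2(m-j)})$ and makes the integral zero.
This proves the claim.

At most $\lambda^{-(1+\sigma)(2m-j)}$ pairs have a given $j$. So~\eqref{e:L2}
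is at most $C\sum_{j\leq m}\lambda^{m-(1-\sigma)j}\leq Cm\lambda^{\sigma m}$.
\end{proof}

\subsection{Entropy and regularization}

We write $H(X)$ and $H(X\mid Y)$ for Shannon entropy and conditional entropy,
with logarithms in base $1/\lambda$. The following standard pigeonholing lemma
lets us pass between entropies and cardinalities.

\begin{lemm}\label{l:reg}
Fix $N\in\mathbb N$ and $C\geq1$, and let $n$ be large. Let $X_1,\dots,X_N$ be
random variables, each taking at most $e^{Cn}$ values. Then there is an event
$\mathcal E$ of probability at least $n^{-O(1)}$ with the following property.
Conditionally on $\mathcal E$, the nonzero probabilities of the values of each
$X_i$ agree up to a factor $n^{O(1)}$.
\end{lemm}

\begin{proof}
Call the events $\{X_i=x\}$ atoms. The atoms of probability less than
$e^{-2Cn}$ have total probability at most $1/2$. By dyadic pigeonholing there
is an event $\mathcal E$ of probability $\beta\geq n^{-O(1)}$ such that, for
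each $i$, the atoms of $X_i$ meeting $\mathcal E$ have the same probability up
to a factor $2$.

As long as some atom $Q$ satisfies
$0<\mathbb P(\mathcal E\cap Q)<\beta\,\mathbb P(Q)/(2N)$, remove it from
$\mathcal E$. Each atom is removed at most once, so the total loss is at most
$\beta/2$. The remaining event has the required property.
\end{proof}

We call a variable with this property \emph{regular}. A regular variable $X$
takes $\lambda^{-H(X)+o(n)}$ values. If $X$ and $(X,Y)$ are both regular then,
given any value of $X$, the variable $Y$ takes $\lambda^{-H(Y\mid X)+o(n)}$
values, each with conditional probability $\lambda^{H(Y\mid X)+o(n)}$. Here
and below only values of positive probability are counted.

\section{Uniform decay bound}\label{s:decay}

In this section we upgrade Lemma~\ref{l:L2} to a bound which is uniform in
$t$, and deduce Theorem~\ref{t:net}. We fix a set $S$ from
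Lemma~\ref{l:slopes} and a function $\psi$ as in~\eqref{e:psi}.

\subsection{The projection theorem}

Let $N_\delta$ denote the covering number by balls of radius $\delta$. We need
Bourgain's projection theorem~\cite{Bourgain}, in the form stated by
He~\cite[Theorem~1]{He}.

\begin{prop}\label{p:proj}
For each $\kappa\in(0,1)$ there is $\varepsilon>0$ such that the following
holds for every $C_0$ and all sufficiently small $\delta>0$. Let
$\alpha\in[\kappa,2-\kappa]$, let $\mathcal A\subset[0,1]^2$ satisfy
$N_\delta(\mathcal A)\geq\delta^{-\alpha}$, and let $\nu$ be a probability
measure on $[-C_0,C_0]$. Assume that for all $\tau\in[\delta,1]$,
$x\in\mathbb R^2$ and $y\in\mathbb R$
\begin{equation}\label{e:noncon}
N_\delta(\mathcal A\cap B(x,\tau))\leq
\delta^{-\varepsilon}\tau^\kappa N_\delta(\mathcal A),\qquad
\nu([y-\tau,y+\tau])\leq\delta^{-\varepsilon}\tau^\kappa.
\end{equation}
Then for all $y$ in a set of $\nu$-measure at least $1-\delta^\varepsilon$,
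every $\mathcal A'\subset\mathcal A$ with
$N_\delta(\mathcal A')\geq\delta^\varepsilon N_\delta(\mathcal A)$ satisfies
$$
N_\delta\big(\{t-sy\colon(s,t)\in\mathcal A'\}\big)
\geq\delta^{-\alpha/2-\varepsilon}.
$$
\end{prop}

In~\cite{He} the number $\alpha$ is fixed and the size hypothesis reads
$N_\delta(\mathcal A)\geq\delta^{-\alpha+\varepsilon}$. After decreasing
$\varepsilon$, that statement covers a neighborhood of $\alpha$. The
uniformity in $\alpha$ therefore follows by compactness.

\subsection{Lines along a slice}

Let $z:S\to\mathbb R$ be a Borel function. It selects one line
$\{\pi_s=z(s)\}$ for each slope. For $w\in D^n$ write
$w[a,b):=w_a\dots w_{b-1}$, and for $(s,w)\in S\times D^n$ put
$$
t_a:=\lambda^{-a}\big(z(s)-\pi_sp_{w[0,a)}\big),\qquad0\leq a\leq n.
$$
Thus $\{\pi_s=t_a\}$ is the preimage of the selected line under $f_{w[0,a)}$.
For $a\leq b\leq n$ we have
\begin{equation}\label{e:zoom}
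t_a=\pi_sp_{w[a,b)}+\lambda^{b-a}t_b.
\end{equation}
Fix $\Lambda$ such that $|\pi_sv|\leq(1-\lambda)\Lambda$ for $|s|\leq A$,
$v\in D$, and such that $\psi(s,x)=0$ for $|x|>\Lambda$. Then $G_m(s,t)=0$ for
$|t|>\Lambda$. Also, $|t_n|\leq\Lambda$ implies $|t_a|\leq\Lambda$ for all
$a\leq n$. Define a measure on $S\times D^n$ by
$$
\mathbf m_{n,z}:=\lambda^{\sigma n}\,\mathbf 1_{\{|t_n|\leq\Lambda\}}\cdot
(\text{Lebesgue}\times\text{counting}).
$$
By~\eqref{e:slice} and~\eqref{e:zoom}, for given $s$ and $w[0,a)$,
\begin{equation}\label{e:count}
\#\{w[a,b)\colon|t_b|\leq\Lambda\}\leq\lambda^{-\sigma(b-a)-o(n)}.
\end{equation}
In particular,
\begin{equation}\label{e:marginal}
\text{the marginal of $\mathbf m_{n,z}$ on $S\times D^a$ is at most }
\lambda^{-o(n)}\mathbf m_{a,z}.
\end{equation}

An \emph{admissible sequence} is a sequence of triples $(n,z,\mathbb P)$ with
$n\to\infty$, where $z$ is as above and $\mathbb P$ is a probability measure
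satisfying
$$
\mathbb P\leq\lamb da^{-o(n)}\mathbf m_{n,z}.
$$
Admissibility survives conditioning on an event of probability
$\lambda^{o(n)}$. By~\eqref{e:marginal}, it also survives passing to the
marginal on $S\times D^{n'}$ when $n/2\leq n'\leq n$.

Let $[x]_j$ be the dyadic interval containing $x$ whose length lies in
$(\lambda^j/2,\lambda^j]$. The line at time $a$, seen at resolution
$\lambda^j$, is the random square
$$
L(a,j):=[s]_j\times[t_a]_j.
$$
It is a function of $s$ and $w[0,a)$.

\begin{lemm}\label{l:ent}
Along an admissible sequence we have, uniformly in $0\leq j\leq n$ and
$0\leq a\leq b\leq n$,
\begin{align}
\label{e:H1} H([s]_j)&\geq j-o(n),\\
\label{e:H2} H\big(w[a,b)\mid s,\,w[0,a)\big)&\geq\sigma(b-a)-o(n),\\
\label{e:H3} H\big(w[a,b)\mid L(a,b-a)\big)&\leq\sigma(b-a)+o(n),\\
\label{e:H4} H\big(L(a,b-a)\mid[s]_{b-a},\,w[a,b)\big)&=O(1).
\end{align}
\end{lemm}

\begin{proof}
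Let $q(s,w)\leq\lambda^{\sigma n-o(n)}$ be the density of $\mathbb P$, and let
$q(s)$ be the density of its first marginal. By~\eqref{e:marginal} we have
$q(s)\leq\lambda^{-o(n)}$, which gives~\eqref{e:H1}.

Jensen's inequality gives $\mathbb E\log q(s)\geq-C$. Therefore
$$
H(w\mid s)=\mathbb E\log_{1/\lambda}\frac{q(s)}{q(s,w)}\geq\sigma n-o(n).
$$
Expand the left-hand side by the chain rule along the blocks $w[0,a)$,
$w[a,b)$, $w[b,n)$. By~\eqref{e:count} the first and third terms are at most
$\sigma a+o(n)$ and $\sigma(n-b)+o(n)$. This proves~\eqref{e:H2}.

Given a value of $L(a,b-a)$, choose a point $(s_*,t_*)$ in it with
$s_*\in S$. By~\eqref{e:zoom}, each compatible word $v=w[a,b)$ satisfies
$|\pi_{s_*}p_v-t_*|\leq C\lambda^{b-a}$. So~\eqref{e:slice}
gives~\eqref{e:H3}. Finally, by~\eqref{e:zoom} the pair
$([s]_{b-a},w[a,b))$ determines $t_a$ up to $O(\lambda^{b-a})$, which
gives~\eqref{e:H4}.
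\end{proof}

\subsection{Growth of dimension}

We say that an exponent $\gamma$ is \emph{attained} if there is
$\eta\in(0,1/2]$ with the following property. For every admissible sequence
and all integers $r=\eta n+O(1)$,
\begin{equation}\label{e:attained}
L(n,r)\text{ takes at least }\lambda^{-(1+\gamma)r+o(n)}\text{ values.}
\end{equation}
The slope alone accounts for $\gamma=0$. Separation gives a first improvement.

\begin{lemm}\label{l:start}
The exponent $\sigma/6$ is attained.
\end{lemm}

\begin{proof}
Take $\eta=1/2$ and $m=\lfloor r/6\rfloor$. Fix $s$ and $w[0,n-m)$.
By~\eqref{e:expsep}, different choices of $w[n-m,n)$ give values of $t_n$ at
distance at least $C^{-1}\lambda^{5m}$, which exceeds $\lambda^r$ for large
$n$. So $[t_n]_r$ determines $w[n-m,n)$. By~\eqref{e:H1} and~\eqref{e:H2},
$$
H(L(n,r))\geq H([s]_r)+H\big([t_n]_r\mid s,\,w[0,n-m)\big)
\geq r+\sigma m-o(n).\qedhere
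$$
\end{proof}

Put $\kappa:=\sigma/20$, and take $\varepsilon\in(0,\kappa]$ from
Proposition~\ref{p:proj}. The next lemma is the main step of the proof.

\begin{lemm}\label{l:step}
If $\gamma\in[\sigma/6,1-\sigma/2]$ is attained, then so is
$\gamma+\varepsilon$.
\end{lemm}

\begin{proof}
Suppose that $\gamma$ is attained with $\eta=\eta_0$. Put
$$
B:=\lceil4/\varepsilon\rceil,\qquad\eta:=\frac{\eta_0}{B(1+\eta_0)}.
$$
Take an admissible sequence and $r=\eta n+O(1)$. Changing $r$ by $O(1)$
changes the number of values of $L(n,r)$ by a bounded factor, so we may assume
that $B$ divides $r$. We call the multiples of $r/B$ in $[0,(B+1)r]$
\emph{mesh points}.

Put $T:=[t_n]_r$. Consider $T$ together with the variables $L(a,j)$ and
$w[a,b)$ for which $n-a$, $n-b$ and $j$ are mesh points. There are boundedly
many of them. By Lemma~\ref{l:reg} we may assume that all tuples of these
variables are regular. Indeed, the conditioning preserves admissibility and
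can only decrease the number of values of $L(n,r)$.

\smallskip\noindent
1. We first show that the last digits of $w$ leave much of the slope
undetermined. Put $n':=n-Br$ and $W:=w[n',n)$. Then $n'\geq n/2$ and
$Br=\eta_0n'+O(1)$. We apply~\eqref{e:attained} to the marginal on
$S\times D^{n'}$. By regularity,
$$
H(L(n',Br))\geq(1+\gamma)Br-o(n).
$$
By~\eqref{e:H4} and~\eqref{e:H2},
$$
H([s]_{Br},W)\geq H(L(n',Br),W)-O(1)\geq(1+\gamma+\sigma)Br-o(n).
$$
On the other hand, $H(W)\leq(1+\sigma)Br$ and $H(T)\leq r+O(1)$. So the
function $g(j):=H([s]_j\mid W,T)$ satisfies
\begin{equation}\label{e:g}
g(Br)\geq\gamma Br-r-o(n).
\end{equation}

\smallskip\noindent
2. Next we locate a range of scales in which this entropy is present. Let $R$
minimize $g(j)-(\gamma-\varepsilon)j$ over the mesh points $j\in[r,Br]$.
At $j=r$ this expression is at most $r+O(1)$. If $j>(B-1)r$ then
$g(j)\geq g(Br)-r-O(1)$, so by~\eqref{e:g} the expression is at least
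$(\varepsilon B-2)r-o(n)\geq2r-o(n)$. Hence $R\leq(B-1)r$, and for all mesh
points $i\leq r$
\begin{equation}\label{e:pliss}
H\big([s]_{R+i}\mid[s]_R,W,T\big)=g(R+i)-g(R)\geq(\gamma-\varepsilon)i.
\end{equation}
Write
$$
L_i:=L(n-R,R+i),\qquad Q:=L_0,\qquad v:=w[n-R,n).
$$
The word $v$ is part of $W$, so $H(Q\mid[s]_R,W)=O(1)$ by~\eqref{e:H4}.
Therefore~\eqref{e:pliss} implies
\begin{equation}\label{e:fiber}
H(L_i\mid Q,v,T)\geq H([s]_{R+i}\mid Q,W,T)\geq(\gamma-\varepsilon)i-O(1).
\end{equation}

\smallskip\noindent
3. Given $Q$, the word $v$ is almost independent of $L_r$. Indeed,
by~\eqref{e:H2} and~\eqref{e:H3},
\begin{equation}\label{e:indep}
H(L_r\mid Q)-H(L_r\mid Q,v)=H(v\mid Q)-H(v\mid L_r)\leq o(n).
\end{equation}
Put
$$
h:=H(L_r\mid Q),\qquad h':=H(T\mid Q,v).
$$
With $p_v=(x_v,y_v)$, the identity~\eqref{e:zoom} reads
\begin{equation}\label{e:tn}
t_n=\lambda^{-R}(t_{n-R}-sy_v-x_v).
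\end{equation}
In particular $H(T\mid L_r,v)=O(1)$. Using~\eqref{e:fiber} with $i=r$, we get
\begin{equation}\label{e:hh}
h\geq H(L_r,T\mid Q,v)-O(1)\geq h'+(\gamma-\varepsilon)r-O(1).
\end{equation}

\smallskip\noindent
4. We now check the hypotheses of Proposition~\ref{p:proj} with
$\delta:=\lambda^r$. Condition on one value of $Q$, and map this square to
$[0,1]^2$ by a homothety. Let $\mathcal A$ consist of the images of the
centers of the values of $L_r$. Let $\nu$ be the conditional law of $y_v$.
By regularity, $N_\delta(\mathcal A)=\lambda^{-h+o(n)}$. Since
$\gamma-\varepsilon\geq2\kappa$, by~\eqref{e:hh} we may take
$$
\alpha=\min\big(2-\kappa,\ h/r+o(1)\big)\geq\kappa.
$$

Let $i\leq r$ be a mesh point. By~\eqref{e:fiber} we have
$H(L_i\mid Q)\geq\kappa i-O(1)$. By regularity, a ball of radius $\lambda^i$
therefore contains a proportion at most $\lambda^{\kappa i-o(n)}$ of
$\mathcal A$.

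To bound $\nu$, let $(s_*,t_*)$ be the center of the chosen value of $Q$. All
the points $p_v$ satisfy $|x_v+s_*y_v-t_*|\leq C\lambda^R$, and $R\geq i$.
Confining $y_v$ to an interval of length $2\lambda^i$ thus confines $p_v$ to a
ball of radius $C\lambda^i$. By~\eqref{e:sep} this leaves $O(1)$ possibilities
for the first $i$ digits of $v$. By~\eqref{e:H2} and regularity, each of them
has conditional probability at most $\lambda^{\sigma i-o(n)}$.

Passing from the radii $\lambda^i$ to arbitrary $\tau\in[\delta,1]$ loses a
factor of at most $\delta^{-1/B}\leq\delta^{-\varepsilon/4}$.
So~\eqref{e:noncon} holds for large $n$.

\smallskip\noindent
5. Choose a value of $v$ of positive conditional probability such that $y_v$
satisfies the conclusion of Proposition~\ref{p:proj}. Let
$\mathcal A'\subset\mathcal A$ correspond to the values of $L_r$ which are
compatible with it. By~\eqref{e:indep} and regularity,
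$N_\delta(\mathcal A')\geq\lambda^{o(n)}N_\delta(\mathcal A)$.

Given our values of $Q$ and $v$, the variable $T$ takes $\lambda^{-h'+o(n)}$
values. By~\eqref{e:tn}, the image of $\mathcal A'$ under
$(s,t)\mapsto t-sy_v$ is then covered by $\lambda^{-h'-o(n)}$ intervals of
length $\delta$. It follows that
$$
h'\geq(\alpha/2+\varepsilon)r-o(n).
$$
If $\alpha=2-\kappa$, this gives $h'\geq(\gamma+\varepsilon)r-o(n)$, because
$\gamma\leq1-\sigma/2$. Otherwise $2h'\geq h+2\varepsilon r-o(n)$,
and~\eqref{e:hh} gives the same bound.

Finally, $Q$ determines $[s]_r$ since $R\geq r$. By~\eqref{e:H1},
$$
H(L(n,r))\geq H([s]_r)+h'\geq(1+\gamma+\varepsilon)r-o(n).\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{t:net}}

By Lemma~\ref{l:start} and finitely many applications of Lemma~\ref{l:step},
some exponent $\gamma>1-\sigma/2$ is attained. Fix the corresponding $\eta$.
We play this against the $L^2$ estimate.

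\begin{prop}\label{p:decay}
There is $c>0$ such that for all large $m$
$$
\big|\{s\in S\colon\sup_t|G_m(s,t)|>\lambda^{cm}\}\big|\leq\lambda^{cm}.
$$
\end{prop}

\begin{proof}
Suppose not. Then along a sequence $m\to\infty$ there are Borel functions
$z:S\to\mathbb R$ with $\int_S|G_m(s,z(s))|\,ds\geq\lambda^{o(m)}$. (Since
$G_m$ is continuous, we can choose $z$ with rational values.)

Write $m=n+r$ with $r=\eta n+O(1)$. Splitting each word after its first $n$
digits gives
$$
G_m(s,z(s))=\lambda^{\sigma n}\sum_{w\in D^n}G_r(s,t_n).
$$
Hence $\int|G_r(s,t_n)|\,d\mathbf m_{n,z}\geq\lambda^{o(n)}$.
By~\eqref{e:slice}, the total mass of $\mathbf m_{n,z}$ and the supremum of
$|G_r|$ on $S\times\mathbb R$ are both at most $\lambda^{-o(n)}$. So there is
$\beta=\lambda^{o(n)}$ such that the event $\{|G_r(s,t_n)|\geq\beta\}$ has
$\mathbf m_{n,z}$-measure at least $\lambda^{o(n)}$. The normalized
restrictions of $\mathbf m_{n,z}$ to these events form an admissible sequence.

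By~\eqref{e:attained}, at least $\lambda^{-(1+\gamma)r+o(n)}$ dyadic squares
of side comparable to $\lambda^r$ contain a point $(s,t)$ with $s\in S$ and
$|G_r(s,t)|\geq\beta$. On the $\lambda^r$-neighborhood of such a point, at
most $\lambda^{-\sigma r-o(n)}$ words contribute to $G_r$,
by~\eqref{e:slice}. So $G_r$ has Lipschitz constant at most
$\lambda^{-r-o(n)}$ there. Consequently $|G_r|\geq\beta/2$ on a disk of radius
$\lambda^{r+o(n)}$ inside this neighborhood. These disks have bounded overlap,
so
$$
\iint|G_r|^2\,ds\,dt\geq\lambda^{(1-\gamma)r+o(n)}.
$$
Since $1-\gamma<\sigma/2$, this contradicts Lemma~\ref{l:L2}.
\end{proof}

We apply the Borel--Cantelli lemma and let the measure of $S$ tend to $2A$.
For every $\psi$ as in~\eqref{e:psi} we obtain
\begin{equation}\label{e:summable}
\sum_m\sup_t|G_m(s,t)|<\infty\quad\text{for almost every }s.
\end{equation}

Now fix $\theta>0$ and a Lipschitz function $\chi\geq0$ of integral $1$
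supported in $[-\theta,\theta]$. The functions
$$
U_m(s,t):=\lambda^{\sigma m}\sum_{w\in D^m}
\chi\big(\lambda^{-m}(t-\pi_sp_w)\big)
$$
are probability densities in $t$, and they converge weakly to $\pi_s\mu$.
Let $\zeta$ be a Lipschitz function supported in $[-A,A]$ and equal to $1$ on
$[-A+1,A-1]$. Then
$$
\psi(s,x):=\zeta(s)\Big(\lambda^\sigma\sum_{v\in D}
\chi\big(\lambda^{-1}(x-\pi_sv)\big)-\chi(x)\Big)
$$
satisfies~\eqref{e:psi}, and $U_{m+1}-U_m=G_m$ for $|s|\leq A-1$.

Since $A$ is arbitrary, \eqref{e:summable} shows that for almost every $s$ the
functions $U_m(s,\cdot)$ converge uniformly. The limit is a continuous density
$u_s$ of $\pi_s\mu$, so it does not depend on $\chi$. If $J\subset\{u_s>0\}$
is compact then $U_m(s,\cdot)>0$ on $J$ for large $m$. This means that the
left-hand side of~\eqref{e:net} is at most $\theta\lambda^m$. Taking a
sequence $\theta\to0$ proves Theorem~\ref{t:net}.

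\section{Covering intervals}\label{s:cover}

We now turn~\eqref{e:net} into an open condition which produces intervals, and
use it to prove Theorems~\ref{t:sum}, \ref{t:stable} and~\ref{t:plane}.

\subsection{Covering functionals}

Let $(\lambda,D)$ be a homogeneous system in $\mathbb R^d$ with attractor $F$.
We call a linear functional $\pi$ on $\mathbb R^d$ \emph{covering} if there
exist $\xi\in F$, $\theta>0$ and $m\geq1$ such that
\begin{equation}\label{e:cover}
\min_{w\in D^m}\big|t-\pi(f_w(\xi)-\xi)\big|\leq\theta\lambda^m/2
\quad\text{for all }t\in[-\theta,\theta].
\end{equation}

\begin{lemm}\label{l:dense}
If $\dim F>1$, then covering functionals are dense.
\end{lemm}

\begin{proof}
First let the system and the slope $s$ be as in Theorem~\ref{t:net}. Choose
$\xi\in F$ and $\theta>0$ such that $u_s>0$ on $\pi_s\xi+[-2\theta,2\theta]$.
For large $m$ this interval contains $t+(1-\lambda^m)\pi_s\xi$ whenever
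$|t|\leq\theta$. So~\eqref{e:net} implies~\eqref{e:cover} for $\pi_s$.

In general, the Marstrand--Mattila projection theorem~\cite[Chapter~9]{Mattila}
gives $\dim\Pi(F)>1$ for almost every linear map
$\Pi:\mathbb R^d\to\mathbb R^2$. Apply Lemma~\ref{l:sub} to the system
$(\lambda,\Pi(D))$. We obtain a separated homogeneous system of dimension
greater than $1$, whose maps are the projections of maps $f_w$ with $w$ of a
fixed length. By the first paragraph, $\pi_s\circ\Pi$ is covering for
$(\lambda,D)$ for almost every $s$. Letting $s\to0$ and varying $\Pi$, we
approximate any given functional.
\end{proof}

\begin{lemm}\label{l:interval}
If $\pi$ is covering, then there is $\varepsilon_1>0$ with the following
property. If $\varphi\in C^1(\mathbb R^d;\mathbb R)$ satisfies
$\|d\varphi-\pi\|\leq\varepsilon_1$ on the convex hull of $F$, then
$\varphi(F)$ contains an interval.
\end{lemm}

\begin{proof}
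Choose $\varepsilon_1$ so that
$\varepsilon_1\operatorname{diam}F\leq\theta\lambda^m/2$. Suppose that
$z\in\mathbb R$ and $v\in D^n$ satisfy
\begin{equation}\label{e:induct}
|z-\varphi(f_v(\xi))|\leq\theta\lambda^n.
\end{equation}
Take $w$ from~\eqref{e:cover} for $t=\lambda^{-n}(z-\varphi(f_v(\xi)))$.
By the mean value theorem,
$$
\big|\varphi(f_{vw}(\xi))-\varphi(f_v(\xi))-\lambda^n\pi(f_w(\xi)-\xi)\big|
\leq\theta\lambda^{n+m}/2.
$$
So~\eqref{e:induct} holds for the word $vw\in D^{n+m}$. Starting from the
empty word and using compactness of $F$, we conclude that
$\varphi(\xi)+[-\theta,\theta]\subset\varphi(F)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:sum} and~\ref{t:plane}}

For a word $\mathbf a$ in the letters $1,\dots,p$, let $f_{\mathbf a}$ be the
corresponding composition of the maps defining $K$, and let $\rho_{\mathbf a}$
be its signed ratio. The non-lattice assumption enters only through the
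following observation.

\begin{lemm}\label{l:steer}
Let $K$ be non-lattice and fix a word $\mathbf a$. As $\tau\to0^+$, there are
words $\mathbf b$ beginning with $\mathbf a$ such that
$\rho_{\mathbf b}=(1+o(1))\tau$.
\end{lemm}

\begin{proof}
If $\rho_{\mathbf a}<0$, replace $\mathbf a$ by $\mathbf a\mathbf a$. Choose
$i,j$ such that $\ell_i:=-\log\rho_i^2$ and $\ell_j:=-\log\rho_j^2$ have
irrational quotient. The gaps of $\ell_i\mathbb N+\ell_j\mathbb N$ tend to zero
at infinity. So it suffices to append the letters $i$ and $j$, each a suitable
even number of times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sum}]
The first statement follows from the second. By Lemma~\ref{l:sub}, $K$
contains the attractor $K_0$ of a separated homogeneous system with
$\dim K_0>1/k$. Then $F:=K_0^k$ is the attractor of a separated homogeneous
system in $\mathbb R^k$, and $\dim F>1$. By Lemma~\ref{l:dense} there is a
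covering functional $\pi(y)=\sum_ie_iy_i$ such that
$e_i\,\partial_i\varphi(x)>0$ for all $i$.

Choose long words $\mathbf a_i$ with $x_i\in f_{\mathbf a_i}(K)$.
By Lemma~\ref{l:steer}, for small $\tau$ we can extend them to words
$\mathbf b_i$ with
$\rho_{\mathbf b_i}=(1+o(1))\tau e_i/\partial_i\varphi(x)$. Put
$$
\widetilde\varphi(y):=\tau^{-1}
\varphi\big(f_{\mathbf b_1}(y_1),\dots,f_{\mathbf b_k}(y_k)\big).
$$
If the words $\mathbf a_i$ are long enough and $\tau$ is small enough, then
$\|d\widetilde\varphi-\pi\|\leq\varepsilon_1$ on the convex hull of $F$.
By Lemma~\ref{l:interval}, the set
$\tau\widetilde\varphi(F)\subset\varphi(K^k)$ contains an interval. This
interval lies as close to $\varphi(x)$ as we wish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
Some defining map reverses orientation. So by Lemma~\ref{l:sub}, $E$ contains
the attractor $F$ of a homogeneous system with $\dim F>1$. Let $\pi\neq0$ be
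a covering functional for it, and let $x\in E$ satisfy $d\varphi(x)\neq0$.

Choose a long composition $g_1$ of the defining maps with $x\in g_1(E)$. The
orthogonal parts generate a dense subsemigroup of the compact group
$\mathrm O(2)$. Hence there are a composition $g_2$ and a number $\tau>0$ such
that $\tau^{-1}d\varphi(x)\circ d(g_1g_2)$ is as close to $\pi$ as we wish.
If $g_1$ is long enough, Lemma~\ref{l:interval} applies to
$\tau^{-1}\varphi\circ g_1g_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:stable}}

After a perturbation the slope drifts slowly, and it has to be corrected from
time to time. We do this by constructing a recurrent compact set in the sense
of~\cite{MY}.

Take $F=K_0^2$ as above. The map $s\mapsto u_s\in C_0(\mathbb R)$ is
measurable, since it is the almost everywhere limit of the continuous maps
$s\mapsto U_m(s,\cdot)$. By Lusin's theorem it is continuous on a set $S_1$ of
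positive measure, consisting of slopes which have the sign of $c$ and satisfy
Theorem~\ref{t:net}. Let $s_0\in S_1$ be a density point. As in the proof of
Lemma~\ref{l:dense}, choose $\xi=(\xi_1,\xi_2)\in F$, $\theta$ and $m$ such
that~\eqref{e:cover} holds for $\pi_{s_0}$ and
\begin{equation}\label{e:positive}
u_s>0\quad\text{on }\pi_s\xi+[-2\theta,2\theta]
\end{equation}
for $s=s_0$.

To each pair of words $\mathbf a,\mathbf b$ associate the map
$$
\mathcal T_{\mathbf a,\mathbf b}(s,t):=\frac1{\rho_{\mathbf a}}
\Big(s\rho_{\mathbf b},\
t-(f_{\mathbf a}(\xi_1)-\xi_1)-s(f_{\mathbf b}(\xi_2)-\xi_2)\Big).
$$
We have $\mathcal T_{\mathbf a\mathbf a',\mathbf b\mathbf b'}
=\mathcal T_{\mathbf a',\mathbf b'}\circ\mathcal T_{\mathbf a,\mathbf b}$.
A word $w\in D^n$ of the homogeneous system defining $F$ is such a pair, and
its map is
$$
\mathcal T_w(s,t)=\big(s,\ \lambda^{-n}(t-\pi_s(f_w(\xi)-\xi))\big).
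$$
Choose $s_-<s_0<s_+$ in $S_1$ and put
$\mathcal R:=[s_-,s_+]\times[-\theta,\theta]$. We claim that if $s_\pm$ are
close enough to $s_0$, then each $(s,t)\in\mathcal R$ is sent into the
interior of $\mathcal R$ by some $\mathcal T_{\mathbf a,\mathbf b}$ with
$\mathbf a,\mathbf b$ nonempty.

For $s_-<s<s_+$ this follows from~\eqref{e:cover} by continuity in $s$. Now
let $s=s_\pm$. By Lemma~\ref{l:steer} there is a pair $\mathbf a,\mathbf b$
with $s\rho_{\mathbf b}/\rho_{\mathbf a}\in(s_-,s_+)$. Its map sends
$\{s\}\times J$ into the interior of $\mathcal R$, for some nonempty bounded
open interval $J$. Moreover, \eqref{e:positive} holds for $s$ by continuity on
$S_1$. So by~\eqref{e:net}, for large $n$ there is $w\in D^n$ with
$$
\pi_sp_w\in t+\pi_s\xi-\lambda^n(J+\pi_s\xi).
$$
This says that $\mathcal T_w(s,t)\in\{s\}\times J$, and the claim follows.
By compactness, finitely many pairs suffice, and we can keep the images at a
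fixed positive distance from $\partial\mathcal R$.

We turn to the perturbed systems. For $z\in\mathbb R$ and words
$\mathbf a,\mathbf b$, put
$$
P(\mathbf a,\mathbf b):=\frac1{g_{\mathbf a}'(\xi_1)}
\Big(c\,h_{\mathbf b}'(\xi_2),\
z-g_{\mathbf a}(\xi_1)-c\,h_{\mathbf b}(\xi_2)\Big).
$$
The maps $g_i,h_i$ contract uniformly, and $\log|g_i'|$, $\log|h_i'|$ have
H\"older seminorm $O(\varepsilon_0)$. Summing a geometric series, we see that
$\log|g_{\mathbf a}'|$ and $\log|h_{\mathbf b}'|$ vary by $O(\varepsilon_0)$
on $I_0$, uniformly in the words. Therefore, if
$P(\mathbf a,\mathbf b)\in\mathcal R$ and $(\mathbf a',\mathbf b')$ is one of
our finitely many pairs, then
$$
P(\mathbf a\mathbf a',\mathbf b\mathbf b')
=\mathcal T_{\mathbf a',\mathbf b'}\big(P(\mathbf a,\mathbf b)\big)
+O(\varepsilon_0).
$$
For small $\varepsilon_0$ we can thus extend both words indefinitely while
staying in $\mathcal R$. In the limit we obtain $z\in K_1+cK_2$.

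It remains to start the process. By Lemma~\ref{l:steer}, fix
$\mathbf a,\mathbf b$ with $c\rho_{\mathbf b}/\rho_{\mathbf a}\in(s_-,s_+)$,
and put
$$
I:=\big\{z\colon|z-f_{\mathbf a}(\xi_1)-cf_{\mathbf b}(\xi_2)|
<\theta|\rho_{\mathbf a}|/2\big\}.
$$
For small $\varepsilon_0$ we have $P(\mathbf a,\mathbf b)\in\mathcal R$ for all
$z\in I$. This completes the proof of Theorem~\ref{t:stable}.

\end{document}
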